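\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theo]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\diag}{diag}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Cf}{\mathbb{C}_p^{\flat}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
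\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\Drig}{\mathrm{D}_{\mathrm{rig}}^{\dagger}}
\newcommand{\Ypar}{Y_{\mathrm{par}}}
\newcommand{\Vpar}{V_{\mathrm{par}}}
\newcommand{\Xtri}{X_{\mathrm{tri}}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\Bmax}{B_{\mathrm{max}}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\begin{document}
\title{Modularity of Paraboline Galois Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a finite extension $K$ of $\Q_p$, we show that every irreducible component of a paraboline variety of $K$, and in particular of the trianguline variety, is finite over a Fredholm hypersurface and contains a dense set of potentially crystalline points. We deduce, under the Taylor--Wiles hypotheses, that the eigenvarieties of a definite unitary group are exactly the loci where the Galois representation lies on the paraboline varieties at $p$. This is an overconvergent Fontaine--Mazur theorem in every dimension, with no condition on the $p$-adic fields, the weights or the slopes. It implies automorphy lifting for all regular de Rham representations, and the potentially semistable Breuil--M\'ezard conjecture for $\GL_n$ when $p\nmid 2n$.
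\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a finite extension $K/\Q_p$ of degree $d$. Huang \cite{Hua} and Breuil--Ding \cite{BD} introduced the \textit{paraboline varieties}, which generalize the \textit{trianguline varieties} of \cite{BHS1}, and showed that the eigenvarieties of definite unitary groups map to them. The aim of this article is the converse. Under the Taylor--Wiles hypotheses, a global Galois representation which lies on the paraboline varieties at the places above $p$ comes from a point of the eigenvariety. We begin by recalling the local objects.

Let $C$ be a large finite extension of $\Q_p$ and let $\bar r:G_K\to\GL_n(k_C)$ be continuous. Write $R^{\Box}_{\bar r}$ for its framed deformation ring, $\fX_{\bar r}$ for the rigid generic fiber of that ring, and $\cT_K$ for the space of continuous characters of $K^\times$. A $(\varphi,\Gamma_K)$-module over the Robba ring is \textit{trianguline with parameter} $\delta\in\cT_K^n$ if it has an increasing filtration with graded pieces $\cR(\delta_1),\dots,\cR(\delta_n)$. The parameter is \textit{regular} if $H^0$ and $H^2$ of $\cR(\delta_i/\delta_j)$ vanish for $i\ne j$. This excludes a discrete set of values of $\delta_i/\delta_j$. The trianguline variety
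$$\Xtri(\bar r)\subset\fX_{\bar r}\times\cT_K^n$$
is the Zariski closure of the set of $(r,\delta)$ such that $\Drig(r)$ is trianguline with regular parameter $\delta$. For a paraboline variety
$$\Ypar(\bar r)\subset\fX_{\bar r}\times\cT$$
one allows $l\le n$ graded pieces. Each is a twist by a character of a de Rham module with given weights and a given irreducible Weil--Deligne representation, and $\cT$ is the space of these twists (see \S\ref{SS:Par}). Restriction of characters to $\cO_K^\times$ maps $\Ypar(\bar r)$ to a weight space $\cW$ of dimension $ld$.

The variety $\Ypar(\bar r)$ is known to be equidimensional of dimension $d_0+ld$, where
$$d_0:=n^2+d\,\frac{n(n-1)}{2},$$
and much is known about its local structure (\cite{BHS3}, \cite{BD}). These results leave open the possibility of a small component, lying over a disc in $\cW$ that contains no locally algebraic weight. An eigenvariety has no such components, because it is built from a compact operator. Our first result says that $\Ypar(\bar r)$ has the same structure, although no operator is at hand (see Theorems \ref{Thm:Fredholm} and \ref{Thm:Density}).

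\begin{Theo}\label{IntroLocal}
Let $p$, $K$, $n$ and $\bar r$ be arbitrary, and let $Z$ be an irreducible component of $\Ypar(\bar r)$.
\begin{enumerate}
\item There is a finite morphism $\Ypar(\bar r)\to\UU^{d_0}\times\cW\times\mathbb{A}^1$ over $\cW$ which maps $Z$ onto a Fredholm hypersurface. Here $\UU$ is the open unit disc.
\item The image of $Z$ in $\cW$ is Zariski open.
\item Potentially crystalline points with regular weights are Zariski dense in $Z$. For $\Xtri(\bar r)$, crystalline points are Zariski dense.
\end{enumerate}
\end{Theo}

The main step is a boundedness theorem (Theorem \ref{Thm:Bounded}). Consider all lattices in all trianguline representations whose parameter lies in a given affinoid, with coefficients in arbitrary finite extensions of $\Q_p$. We show that their reductions modulo $p$ lie in a single nilpotent thickening of the reduced Emerton--Gee stack. For potentially semistable representations of fixed type, such a bound comes from Breuil--Kisin modules. These are not available here, and we use instead a Gram--Schmidt process that is compatible with Tate's normalized traces.

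We turn to the automorphic side. Let $\mathcal{G}$ be a definite unitary group for a CM extension $F/F^+$ split above $p$, and let $\bar\rho:G_F\to\GL_n(k_C)$ be automorphic for $\mathcal{G}$. Let $\fX_{\bar\rho,S}$ be its space of conjugate self-dual deformations unramified outside a finite set $S$ of split places. For each $v\mid p$ choose a paraboline variety $\Ypar(\bar\rho_v)\subset\fX_{\bar\rho_v}\times\cT_v$. To this choice and a tame level $U^p$ corresponds an eigenvariety $\cE(U^p)\subset\fX_{\bar\rho,S}\times\prod_{v\mid p}\cT_v$. Our main theorem determines it (see Theorem \ref{Thm:Main}, and \S\ref{SS:Settings} for the hypotheses).

\begin{Theo}\label{IntroMain}
Assume the Taylor--Wiles hypotheses, and let $U^p$ be deep enough at the places of $S$. Then the points of $\cE(U^p)$ are exactly the pairs $(\rho,(\delta_v)_v)$ such that
$$(\rho_v,\delta_v)\in\Ypar(\bar\rho_v)\quad\text{for all }v\mid p.$$
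Moreover, every irreducible component of $\prod_{v\mid p}\Ypar(\bar\rho_v)$ occurs in the patched eigenvariety.
\end{Theo}

\begin{Cor}\label{IntroTri}
Under the same hypotheses, let $\rho\in\fX_{\bar\rho,S}$ be trianguline with regular parameter at each place above $p$. Then $\rho$ is attached to an overconvergent eigenform of finite slope on $\mathcal{G}$.
\end{Cor}

A general semistable representation lies on the trianguline variety, even when its parameter is not regular (Proposition \ref{Prop:Semistable}). Theorem \ref{IntroMain} therefore has consequences for classical automorphic forms (see Theorem \ref{Thm:deRham} and Corollary \ref{Cor:BM}).

\begin{Theo}\label{IntrodR}
Let $p>2$ and let $F$ be an imaginary CM field with $\zeta_p\notin F$. Let $\rho:G_F\to\GL_n(\overline{\Q}_p)$ be continuous and unramified almost everywhere, with $\rho^c\cong\rho^\vee\otimes\varepsilon^{1-n}$. Suppose that $\rho$ is de Rham with regular weights at the places above $p$, that $\bar\rho$ is automorphic, and that $\bar\rho(G_{F(\zeta_p)})$ is adequate. Then $\rho$ is automorphic.
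\end{Theo}

\begin{Cor}
If $p\nmid 2n$, the geometric Breuil--M\'ezard conjecture holds for all potentially semistable deformation rings of regular weight of all $\bar r:G_K\to\GL_n(k_C)$.
\end{Cor}

To pass from Theorem \ref{IntroLocal} to Theorem \ref{IntroMain}, we must know that a potentially crystalline point on each component is automorphic. We get this from the lifting theorems of \cite{BLGGT} and \cite{BLGG}. They require the point to be potentially diagonalizable, and we verify this hypothesis in the appendix, using Colmez's theorem that $\overline{\Q}_p$ is dense in $\BdR^+$.

Finally, we discuss earlier work. That trianguline representations should be overconvergent of finite slope was conjectured by Kisin \cite{Kis03} for $\GL_2/\Q$ and by Hansen \cite{Han} in general. Emerton \cite{Em11} proved it for $\GL_2/\Q$, under hypotheses on $\bar\rho$, by means of the $p$-adic local Langlands correspondence for $\GL_2(\Q_p)$. Breuil, Hellmann and Schraen \cite{BHS1} showed that the patched eigenvariety is a union of components of the trianguline variety, and conjectured that all components with a crystalline point occur. Theorem \ref{IntroMain} proves this, and Theorem \ref{IntroLocal} shows that there are no other components. Our global argument rests on their theorem and on its paraboline version in \cite{BD}. The use of the reduced Emerton--Gee stack to obtain finiteness statements is an idea of Emerton, Gee, Pan and Zhu \cite{EGPZ}, who apply it to potentially semistable deformation rings. Among the known cases of the Breuil--M\'ezard conjecture are $\GL_2(\Q_p)$ (starting with \cite{Kis09}), minimal weight for $n=2$ \cite{GK} and, in the potentially crystalline case, for $n=3$ \cite{BLL}, and generic tame types over unramified fields \cite{LLHLM}.

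\medskip
\textbf{Notation and convention.}

The field $C$ contains the images of all embeddings of $K$ and is enlarged whenever convenient. It has uniformizer $\varpi$ and residue field $k_C$. The letter $E$ denotes a finite extension of $C$, and $\eta$ an embedding $K\hookrightarrow C$. Points of rigid spaces are classical points, and $|p|=p^{-1}$.

Uniformizers correspond to geometric Frobenius elements. The cyclotomic character $\varepsilon$ has Hodge--Tate--Sen weight $1$. Weights are \textit{regular} if they are distinct for each $\eta$. For $b=(b_\eta)_\eta\in\Z^d$ we write $z^b$ for the algebraic character $\prod_\eta\eta^{b_\eta}$ of $K^\times$. We write $\mathbf{D}$ for Berger's functor \cite{Ber08} from filtered $(\varphi,N,G_K)$-modules to $(\varphi,\Gamma_K)$-modules. A Weil--Deligne representation is \textit{generic} if it has no nonzero map to its cyclotomic twist. A representation of $G_F$ is \textit{automorphic} if it comes from a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_n(\mathbb{A}_F)$. Adequacy is defined in \cite{Tho}.

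\section{Reductions of Trianguline Representations}\label{S:Red}

In this section we fix a finite Galois extension $L/K$ and an affinoid subdomain $\Omega\subset\cT_L^n$. We say that $r:G_K\to\GL_n(\cO_E)$ is \textit{of type} $\Omega$ if, after enlarging $E$, the module $\Drig(r|_{G_L})$ is trianguline with parameter in $\Omega(E)$. No regularity is assumed.

A \textit{constant} is a positive real number depending only on $L$, $n$ and $\Omega$, and \textit{bounded} means bounded by a constant. In particular, constants are independent of $r$ and $E$.

\subsection{A Bounded Family of $(\varphi,\Gamma_L)$-modules}

\begin{Lemma}\label{Lem:Family}
There are an affinoid $\Sp B\to\Omega$ and a $(\varphi,\Gamma_L)$-module $D_B$ over $B$, filtered with graded pieces $\cR_B(\delta_1),\dots,\cR_B(\delta_n)$, with the following property. If $A$ is a finite local $C$-algebra, then every triangulated $(\varphi,\Gamma_L)$-module over $A$ with parameter in $\Omega(A)$ is the pullback of $D_B$ along some map $\Sp A\to\Sp B$ over $\Omega$.
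\end{Lemma}

\begin{proof}
Suppose that $B'$ and $D'$ have this property for the first $i-1$ steps of the filtration. By \cite[Thms.~4.4.3, 4.4.5]{KPX}, the cohomology of $D'(\delta_i^{-1})$ is computed, compatibly with base change, by a complex $P^0\to P^1\to P^2$ of finite projective $B'$-modules. We may assume that $P^1$ is free of rank $k$. Let $B$ be the quotient of $B'\langle x_1,\dots,x_k\rangle$ over which $(x_1,\dots,x_k)$ is a cocycle. This cocycle defines an extension of $\cR_B(\delta_i)$ by $D'\hot_{B'}B$.

Given $B'\to A$, any class in $H^1(P^\bullet\otimes_{B'}A)$ is represented by a cocycle in $A^k$. After multiplication by a power of $p$, its coordinates are power-bounded and define a map $B\to A$. This multiplication does not change the filtered module underlying the extension. We conclude by induction on $i$.
\end{proof}

\subsection{Overconvergent Lattices}\label{SS:Lattices}

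Let $L_\infty=L(\mu_{p^\infty})$, let $k'$ be its residue field, and let $H=G_{L_\infty}$. For rational $s>0$, let $\widetilde{\bA}^{(0,s]}$ be the ring of $\sum_{k\ge0}p^k[x_k]\in W(\Cf)$ with $v(x_k)+k/s\to\infty$. Let $\bA_L^{(0,s]}$ be its intersection with Fontaine's ring $\bA_L$. For $s$ small, this is a ring of Laurent series in a variable $\pi_L$. We write $\cR_L^{s}$ and $\cR_L^{[s',s]}$ for the rings of analytic functions on the corresponding half-open and closed annuli, and $\widetilde{\cR}^{s}$, $\widetilde{\cR}^{[s',s]}$ for their perfect analogues over $\Cf$. A subscript $E$ means $\otimes_{\Z_p}\cO_E$.

Put $\tL=\widetilde{\bA}^{(0,1]}$, with the norm $|\sum p^k[x_k]|=\max p^{-v(x_k)-k}$, and put
$$\Lambda_m=\varphi^{-m}\big(\bA_L^{(0,p^{-m}]}\big)\subset\tL^H,\qquad X_m=\varphi^{-m}(\pi_L).$$
We use the following facts (\cite[Prop.~4.2.1]{BC}, \cite[\S\S7--9]{Col08}). There are $m_0$ and $c_0>1$ such that, for $m\ge m_0$:
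\begin{enumerate}
\item[(T1)] $\Lambda_m$ is the ring of series $\sum_{k\in\Z}a_kX_m^k$ with $a_k\in W(k')$ and $|a_k||X_m|^k\to0$. Its norm is $\max|a_k||X_m|^k$, and $|X_m|<1$. The rings $\Lambda_m$ are finite over $\Lambda_{m_0}$, and their union is dense in $\tL^H$.
\item[(T2)] There is a $\Lambda_m$-linear, $\Gamma_L$-equivariant projection $R_m:\tL^H\to\Lambda_m$ of norm at most $c_0$.
\item[(T3)] If $\gamma\in\Gamma_L\setminus\{1\}$ is close to $1$ and $m$ is large in terms of $\gamma$, then $|(\gamma-1)x|\ge c_0^{-1}|x|$ for all $x\in\ker R_m$.
\end{enumerate}
We give $\tL_E$ the norm $|\sum x_k\otimes b_k|=\max|x_k||b_k|$, where $(b_k)$ is an orthogonal $\Z_p$-basis of $\cO_E$. Then (T2) and (T3) hold for $\tL_E$ with the same $c_0$.

We now make three choices, in this order. First, increase $m_0$ so that $D_B$ and its filtration are defined over $\cR_L^{s}\hot B$, where $s=p^{-m_0}$. Restrict the $i$-th graded piece to $\cR_L^{[s,s]}\hot B$, transport it by $\varphi^{-m_0}$, and fix finitely many generators $g_{ij}$ of the result.

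Second, choose $\gamma\in\Gamma_L$ as in (T3), generating an open pro-$p$ subgroup that acts trivially on $k'$. By continuity we can take it so close to $1$ that
\begin{equation}\label{eq:gamma}
\Big|\frac{\gamma X_{m_0}}{X_{m_0}}-1\Big|\le\frac{1}{2c_0},\qquad
\gamma g_{ij}-g_{ij}=\sum_k a_{ijk}g_{ik}\ \text{ with }\ |a_{ijk}|\le\frac{1}{2c_0}.
\end{equation}

Third, choose $m\ge m_0$ such that (T3) holds, and write $R=R_m$. Since $|\varphi^{-1}x|\le|x|^{1/p}$ on $\tL$, we have $|\gamma X_m/X_m-1|<1$.

Let $r$ be of type $\Omega$. We enlarge $E$ so that $k_E$ contains $k'$ and $\Drig(r|_{G_L})$ is the fiber $D_x$ of $D_B$ at an $E$-point $x$. Let $T=\cO_E^n$ be the space of $r$, and let $D(T)$ be the \'etale $(\varphi,\Gamma_L)$-module of $T|_{G_L}$ over $\bA_{L,E}$. Put
$$M=\tL\otimes_{\Z_p}T=\tL_E^{\,n},$$
with the supremum norm. The diagonal action of $G_K$ on $M$ is isometric.

The next lemma says that $T$ is overconvergent with a radius independent of $r$. The gluing is modeled on \cite[\S1.3]{Kis06}.

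\begin{Lemma}\label{Lem:Lattice}
There is a $\Gamma_L$-stable finite projective $\bA_{L,E}^{(0,s]}$-submodule $N_0\subset D(T)$ which generates $D(T)$ and satisfies
$$\widetilde{\bA}^{(0,s]}\otimes_{\bA_L^{(0,s]}}N_0=\widetilde{\bA}^{(0,s]}\otimes_{\Z_p}T,\qquad
\cR_L^{[s,s]}\otimes_{\bA_L^{(0,s]}}N_0=D_x^{[s,s]}.$$
\end{Lemma}

\begin{proof}
By \cite{CC} and \cite{Ber02}, there are $s'\le s$, depending on $r$, and a model $N'$ of $D(T)$ over $\bA_{L,E}^{(0,s']}$ such that
$$\widetilde{\bA}^{(0,s']}\otimes N'=\widetilde{\bA}^{(0,s']}\otimes T,\qquad \cR_L^{s'}\otimes N'=D_x^{s'}.$$
Let $U\in\GL_n(\widetilde{\cR}^{s'}_E)$ express a basis of $D_x^s$ in terms of the basis of $T$. Then $U=\varphi^{-1}(UP)$, where $P\in\GL_n(\cR_{L,E}^{s/p})$ is the matrix of $\varphi$. Hence $U$ is defined and invertible at radius $\min(ps',s)$. By iteration, $U\in\GL_n(\widetilde{\cR}_E^{s})$.

The Tate ring $\bA_{L,E}^{(0,s]}$ has a noetherian ring of definition. Its adic spectrum is covered by two rational subsets with rings $\bA_{L,E}^{(0,s']}$ and $\cR_{L,E}^{[s',s]}$. The modules $N'$ and $D_x^{[s',s]}$ agree on the overlap, so they glue to a finite projective module $N_0$ with $\Gamma_L$-action (\cite[Thm.~2.7.7]{KL15}). The identifications with $T$ over $\widetilde{\bA}^{(0,s']}$ and over $\widetilde{\cR}^{[s',s]}$ agree over $\widetilde{\cR}^{[s',s']}$. The intersection of the first two rings inside the third is $\widetilde{\bA}^{(0,s]}$, which gives the first equality. The other assertions hold by construction.
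\end{proof}

Put $N=\Lambda_m\otimes_{\Lambda_{m_0}}\varphi^{-m_0}(N_0)$. Then $M=\tL\otimes_{\Lambda_m}N$ and $M^H=\tL^H\otimes_{\Lambda_m}N$, and $\varphi^m(N)$ generates $D(T)$.

\subsection{Uniformly Bounded Bases}

Fix a primitive idempotent $\mathbf{e}$ of $W(k')\otimes_{\Z_p}\cO_E$. It is fixed by $\gamma$. Put $A_j=\mathbf{e}\Lambda_{j,E}$ for $j\ge m_0$, and $\widetilde{A}=\mathbf{e}\tL_E^H$. Thus $A_j$ is the ring of Laurent series of (T1) with coefficients in $\cO_E$.

The ring $\mathbf{e}\tL_E$ is a finite product of rings with multiplicative norms, which $H$ permutes transitively. Hence $|bx|=|b||x|$ for $b\in\widetilde{A}$ and $x\in\mathbf{e}M$. Let $\cH\subset\widetilde{\cH}$ be the completed fraction fields of $A_m\subset\widetilde{A}$.

\begin{Lemma}\label{Lem:Trace}
The map $R$ extends to an $\cH$-linear projection $\widetilde{\cH}\to\cH$ of norm at most $c_0$, commuting with $\gamma$. On its kernel we have $|(\gamma-1)y|\ge c_0^{-1}|y|$.
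\end{Lemma}

\begin{proof}
By (T1), the elements $x/b$ with $x\in\widetilde{A}$ and $0\ne b\in A_{m_0}$ are dense in $\widetilde{\cH}$. Put $R(x/b)=R(x)/b$ and extend by continuity. By \eqref{eq:gamma} we have $|\gamma b/b-1|\le 1/(2c_0)$. If $R(x)=0$, the inequality for $y=x/b$ follows from (T3) and the identity
$$(\gamma-1)\frac{x}{b}=\frac{(\gamma-1)x}{b}+\frac{\gamma x}{b}\Big(\frac{b}{\gamma b}-1\Big).$$
Such $y$ are dense in the kernel.
\end{proof}

Put $\cN=\cH\otimes_{A_m}\mathbf{e}N$ and $\widetilde{\cN}=\widetilde{\cH}\otimes_{\cH}\cN$. The norm of $\mathbf{e}M^H$ extends to a $\gamma$-invariant norm on the $\widetilde{\cH}$-vector space $\widetilde{\cN}$. By Lemma \ref{Lem:Lattice}, the triangulation of $D_x$ gives a $\gamma$-stable flag $\cN_1\subset\dots\subset\cN_n=\cN$.

The line $\cN_i/\cN_{i-1}$ is spanned by the images of the $g_{ij}$. Choose one of these of which the others are multiples by elements of norm at most $1$, and lift it to $e_i\in\cN_i$. Then \eqref{eq:gamma} gives
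\begin{equation}\label{eq:ui}
\gamma e_i\in u_ie_i+\cN_{i-1},\qquad u_i\in\cH,\quad |u_i-1|\le\frac{1}{2c_0}.
\end{equation}

\begin{Lemma}\label{Lem:GS}
There are a constant $c$ and vectors $f_i\in p^{\Z}e_i+\cN_{i-1}$ such that
$$c^{-1}\max|x_i|\le\Big|\sum x_if_i\Big|\le c\max|x_i|\qquad\text{for all }x_1,\dots,x_n\in\widetilde{\cH}.$$
\end{Lemma}

\begin{proof}
Suppose that $f_1,\dots,f_{i-1}$ have this property on $\widetilde{\cN}_{i-1}=\widetilde{\cH}\otimes\cN_{i-1}$. Write $\gamma f_k=\sum_{j\le k}h_{jk}f_j$, so that $h_{jj}=u_j$. The $h_{jk}$ are bounded because $\gamma$ is an isometry. The operator $R\otimes1$ on $\widetilde{\cN}$, still denoted by $R$, commutes with $\gamma$. It has bounded norm on $\widetilde{\cN}_{i-1}$.

Multiply $e_i$ by a power of $p$ so that its distance from $\widetilde{\cN}_{i-1}$ lies in $[p^{-1},1)$. Choose $y\in\widetilde{\cN}_{i-1}$ with $|e_i+y|\le1$. Then $w=(\gamma-u_i)(e_i+y)$ lies in $\widetilde{\cN}_{i-1}$, and $|w|\le1$. Put
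$$y'=(1-R)y=\sum_{j<i}y_jf_j,\qquad y_j\in\ker R.$$
Since $1-R$ kills $\cN$, we have $(\gamma-u_i)y'=(1-R)w$, which is bounded. Therefore its coordinates
$$(u_j\gamma-u_i)y_j+\sum_{j<k<i}h_{jk}\,\gamma(y_k)$$
are bounded. By Lemma \ref{Lem:Trace} and \eqref{eq:ui}, we have $|(u_j\gamma-u_i)y_j|\ge c_0^{-1}|y_j|$. By descending induction on $j$, all the $y_j$ are bounded.

Hence $f_i:=e_i+Ry=(e_i+y)-y'$ is a bounded vector of $\cN_i$, at distance at least $p^{-1}$ from $\widetilde{\cN}_{i-1}$. For $x=\sum_{j\le i}x_jf_j$ we get $|x_i|\le p|x|$. Applying the induction hypothesis to $x-x_if_i$ bounds the other coordinates.
\end{proof}

\begin{Prop}\label{Prop:Basis}
There are constants $c$ and $\epsilon_1,\epsilon_2,\dots$, with $\epsilon_k\to0$, such that for every $r$ of type $\Omega$:
\begin{enumerate}
\item the operator $\gamma^{p^k}-1$ has norm at most $\epsilon_k$ on $N$;
\item $N$ has a $\Lambda_{m,E}$-basis whose matrix $U\in\GL_n(\tL_E)$, with respect to the basis of $T$, satisfies $|U|\le c$ and $|U^{-1}|\le c$.
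\end{enumerate}
\end{Prop}

\begin{proof}
Let $\|\cdot\|$ be the supremum norm on $\widetilde{\cN}$ for the basis $(f_i)$.

(1) On $\cN=\bigoplus\cH f_i$, write $\gamma-1=\Delta+\nu$ with $E$-linear operators $\Delta$ diagonal and $\nu$ strictly triangular. Then $\|\nu\|$ is bounded. Also $\|\Delta\|\le\theta$, where $\theta<1$ is the maximum of $1/(2c_0)$ and $|\gamma X_m/X_m-1|$. A word in $\Delta$ and $\nu$ vanishes if it contains $\nu$ at least $n$ times. Hence $\|(\gamma-1)^k\|$ is at most a constant times $\theta^k$. Now use that $\gamma^{p^k}-1$ lies in the ideal $(p,\gamma-1)^{k+1}$ of $\Z[\gamma]$.

(2) The norms on $A_m$ and on $(\mathbf{e}N,\|\cdot\|)$ are discretely valued. The associated graded ring of $A_m$ is $k_E[X_m^{\pm1}][\varpi_E]$. This is a polynomial ring in one variable over a graded field, so its homogeneous ideals are principal.

The graded module of $\mathbf{e}N$ is torsion free. It is finitely generated, because $\|\cdot\|$ is equivalent to the norm defined by a finite presentation and the unit ball of $A_m$ is noetherian. It therefore has a homogeneous basis. By completeness, a lift of this basis is an orthogonal basis of $\mathbf{e}N$ over $A_m$. After multiplying by powers of $X_m$, its vectors have norms in $(|X_m|,1]$. The transition matrix between this basis and $(f_i)$ is then bounded, and so is its inverse.

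Add these bases over all $\mathbf{e}$. By Lemma \ref{Lem:GS} we obtain a basis of $N$ for which $U$ is bounded. Moreover, there is a constant $c'$ such that each coordinate form $\ell:M\to\tL_E$ of this basis satisfies $|\ell(x)|\le c'|x|$ for $x\in M^H$. The forms $\ell$ are the rows of $U^{-1}$, so it remains to bound them on all of $M$.

Let $H'\subset H$ be open and normal, and let $\Tr$ be the trace of $H/H'$. By Galois theory there are finitely many $a_k,b_k\in(\Cf)^{H'}$ such that $\sum_ka_k\sigma(b_k)$ is $1$ for $\sigma=1$ and $0$ for the other $\sigma\in H/H'$. Taking $p$-power roots, we may assume that they all have valuation at least $-1/3$. Then $\sum_k[a_k]\sigma[b_k]$ differs from $1$, respectively $0$, by an element of norm at most $p^{-1/3}$. For $y\in\tL_E^{H'}$ it follows that
$$|y|=\Big|\sum_k[a_k]\Tr([b_k]y)\Big|\le p^{1/3}\max_k|\Tr([b_k]y)|.$$
Take $y=\ell(x)$ with $x\in M^{H'}$. As $\ell$ is linear and $H$-equivariant, $\Tr([b_k]y)=\ell(\Tr([b_k]x))$. Hence $|\ell(x)|\le p^{2/3}c'|x|$. The union of the $M^{H'}=\tL^{H'}\otimes N$ is dense in $M$, which finishes the proof.
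\end{proof}

\subsection{Passage to the Emerton--Gee Stack}

Let $\cX$ be the stack over $\Spf\cO_C$ of rank $n$ \'etale $(\varphi,\Gamma_K)$-modules \cite{EG23}. It is limit preserving, and $\cX_{\mathrm{red}}$ is an algebraic stack of finite type over $k_C$, equidimensional of dimension $dn(n-1)/2$ (\cite[\S3.2, Thm.~6.5.1]{EG23}). The natural map $\Spf R^\Box_{\bar r}\to\cX$ is versal, with fibers the formal group $\widehat{\GL}_n$ (\cite[Prop.~3.6.3]{EG23}). Define an ideal $J\subset R_{\bar r}^\Box$ by
$$\Spf(R^\Box_{\bar r}/J)=\Spf R^\Box_{\bar r}\times_{\cX}\cX_{\mathrm{red}}.$$
Then $\varpi\in J$ and $\dim R_{\bar r}^\Box/J=d_0$.

\begin{Theo}\label{Thm:Bounded}
There is $c<1$ such that $|f(r)|\le c$ for all $f\in J$ and all $r\in\fX_{\bar r}$ of type $\Omega$.
\end{Theo}

\begin{proof}
Let $r_i:G_K\to\GL_n(\cO_{E_i})$, for $i\in I$, be the points of type $\Omega$. Put $Q_i=\cO_{E_i}/\varpi$ and $Q=\prod_iQ_i$.

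Apply $\varphi^m$ to the basis of Proposition \ref{Prop:Basis} and reduce modulo $\varpi$. We obtain a basis of the \'etale $(\varphi,\Gamma_L)$-module of $r_i\bmod\varpi$ over $(k'\otimes Q_i)(\!(\pi_L)\!)$. Let $U_i\in\GL_n(\Cf\otimes Q_i)$ be its matrix. There is a constant $h\in\Z$ such that the entries of $U_i^{\pm1}$ lie in $\pi_L^{-h}\cO_{\Cf}\otimes Q_i$.

In this basis, $\varphi$ and $g\in\Gal(L_\infty/K)$ have the matrices $U_i^{-1}\varphi(U_i)$ and $U_i^{-1}r_i(g)g(U_i)$, where $g$ is lifted to $G_K$. These matrices and their inverses therefore have poles of order bounded independently of $i$ and $g$. So they assemble to invertible matrices over $(k'\otimes Q)(\!(\pi_L)\!)$. By Proposition \ref{Prop:Basis}(1), the matrix of $g$ tends to $1$ as $g\to1$, uniformly in $i$.

We have thus constructed an \'etale $\varphi$-module over $(k'\otimes Q)(\!(\pi_L)\!)$ with a continuous semilinear action of $\Gal(L_\infty/K)$. By finite Galois descent to the cyclotomic $\Z_p$-extension of $K$, it defines a morphism $\Spec Q\to\cX$. Its restriction to $\Spec Q_i$ is given by $r_i\bmod\varpi$.

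Since $\cX$ is limit preserving, this morphism factors through $\Spec Q'$ for a finitely generated $k_C$-subalgebra $Q'\subset Q$. The nilradical $\mathfrak{n}$ of $Q'$ satisfies $\mathfrak{n}^a=0$ for some $a$, and $\Spec Q'/\mathfrak{n}$ maps to $\cX_{\mathrm{red}}$. Hence $JQ_i\subset\mathfrak{n}Q_i$ for all $i$. We conclude that $|f(r_i)|\le|\varpi|^{1/a}$ for $f\in J$.
\end{proof}

\section{Global Geometry of Paraboline Varieties}

\subsection{Parameter Spaces}\label{SS:Par}

Fix a partition $n=n_1+\dots+n_l$. For each $i$, fix an absolutely irreducible Weil--Deligne representation $\varrho_i$ of dimension $n_i$ and a collection $\underline{k}_i$ of regular weights of rank $n_i$. We call these data a \textit{shape}.

Let $\varpi_K$ be a uniformizer of $K$. Let $m_i$ be the number of unramified characters whose twist fixes $\varrho_i$; it divides $n_i$. Let $\cT$ be the space of continuous characters of $\prod_i\cO_K^\times\varpi_K^{m_i\Z}$, and $\cW$ that of $(\cO_K^\times)^l$. Then $\cT\cong\cW\times\mathbb{G}_m^l$, and $\cW$ is a finite disjoint union of open polydiscs of dimension $ld$.

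A $(\varphi,\Gamma_K)$-module $D$ is \textit{paraboline with parameter} $\delta\in\cT$ if, after enlarging the coefficients, it has a filtration $0=D_0\subset\dots\subset D_l=D$ with
$$D_i/D_{i-1}\cong\mathbf{D}(M_i)\otimes\cR(\tilde\delta_i).$$
Here $\tilde\delta_i$ extends $\delta_i$ to $K^\times$, and $\mathbf{D}(M_i)$ has Weil--Deligne representation $\varrho_i$ and weights $\underline{k}_i$.

Let $\Vpar(\bar r)\subset\fX_{\bar r}\times\cT$ be the set of $(r,\delta)$ such that $\Drig(r)$ is paraboline with parameter $\delta$, and $\delta$ is generic in the sense of \cite[\S4.2]{BD}. The paraboline variety $\Ypar(\bar r)$ is its reduced Zariski closure. We need only the following facts (\cite[\S3.4]{Hua}, \cite[Thm.~1.6]{BD}):
\begin{quote}
$\Ypar(\bar r)$ is equidimensional of dimension $d_0+ld$, and $\Vpar(\bar r)$ is a smooth, Zariski open and dense subspace.
\end{quote}
For $l=n$ and trivial $\varrho_i$, $\underline{k}_i$, one recovers $\Xtri(\bar r)$ and \cite[Th.~2.6]{BHS1}.

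For $D$ as above, write $\det D_i=\cR(\chi_i)$. The value $\chi_i(\varpi_K)$ is a fixed nonzero scalar times $\prod_{j\le i}\delta_j(\varpi_K^{n_j})$. It therefore defines a unit $a_i\in\cO(\cT)^\times$. Put $a=a_1\cdots a_l$.

\begin{Lemma}\label{Lem:Ineq}
\begin{enumerate}
\item We have $|a_i|\le1$ on $\Ypar(\bar r)$.
\item For every affinoid subdomain $\Omega'\subset\cT$ there is $c<1$ such that $|f(r)|\le c$ for all $f\in J$ and all $(r,\delta)\in\Ypar(\bar r)$ with $\delta\in\Omega'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If one of these inequalities fails at a point, it fails on an affinoid neighborhood of that point. So it suffices to treat the points of $\Vpar(\bar r)$. There, (1) holds because the submodules of an \'etale $\varphi$-module have nonnegative degree.

For (2), choose a finite Galois extension $L/K$ over which all the $\varrho_i$ are unramified. Over $L$, the module $\mathbf{D}(M_i)$ is crystalline with fixed weights and fixed Frobenius eigenvalues. It is therefore trianguline, with parameter in a finite set that does not depend on the filtration of $M_i$. The restriction map $\cT_K^l\to\cT$ is finite, so the characters $\tilde\delta_i\circ N_{L/K}$ stay in an affinoid. Hence all the $r$ in question are of type $\Omega$ for a single $\Omega\subset\cT_L^n$, and Theorem \ref{Thm:Bounded} applies.
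\end{proof}

\subsection{Fredholm Hypersurfaces}

Choose $y_1,\dots,y_{d_0}$ in the maximal ideal $\fm$ of $R^\Box_{\bar r}$ whose images form a system of parameters of $R_{\bar r}^\Box/J$. Define
$$\Psi:\Ypar(\bar r)\to\UU^{d_0}\times\cW\times\mathbb{A}^1,\qquad
(r,\delta)\mapsto\big(y(r),\ \delta|_{(\cO_K^\times)^l},\ a(\delta)^{-1}\big),$$
and let $T$ be the coordinate on $\mathbb{A}^1$.

\begin{Theo}\label{Thm:Fredholm}
The morphism $\Psi$ is finite. Let $Z$ be an irreducible component of $\Ypar(\bar r)$, lying over the connected component $\cW^0$ of $\cW$. Then $\Psi(Z)$ is the zero locus of an entire series
$$P_Z=1+\sum_{k\ge1}c_kT^k,\qquad c_k\in\cO(\UU^{d_0}\times\cW^0),\quad|c_k|\le1.$$
In particular, the image of $Z$ in $\cW^0$ is Zariski open.
\end{Theo}

\begin{proof}
Let $W$ be an affinoid subdomain of the target. On $\Psi^{-1}(W)$ the function $|a|$ is bounded below. By Lemma \ref{Lem:Ineq}(1), each $|a_i|$ is then bounded above and below, so $\delta$ stays in an affinoid of $\cT$. By Lemma \ref{Lem:Ineq}(2), there is $c<1$ such that $|f|\le c$ on $\Psi^{-1}(W)$ for every $f$ in the ideal $(J,y_1,\dots,y_{d_0})$. This ideal contains a power of $\fm$, so $r$ stays in an affinoid of $\fX_{\bar r}$.

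Thus $\Psi^{-1}(W)$ lies in an affinoid subdomain $X_1$ of $\fX_{\bar r}\times\cT$. Choose a larger one $X_2$ in which $X_1$ is relatively compact. Then $\Psi^{-1}(W)$ is closed in $X_2\times W$ and contained in $X_1\times W$. It is therefore affinoid and proper over $W$, hence finite over $W$.

It follows that $\Psi(Z)$ is closed and irreducible of dimension $d_0+ld$, so it is a hypersurface. It does not meet $\{|T|<1\}$. Let $W'\subset\UU^{d_0}\times\cW^0$ be a closed polydisc. Tate algebras are factorial, so $\Psi(Z)$ has a reduced equation $P_k$ on $W'\times\{|T|\le p^k\}$, which we normalize by $P_k|_{T=0}=1$. The quotient $P_{k+1}/P_k$ is a unit on $|T|\le p^k$ with constant term $1$. Hence $|P_{k+1}/P_k-1|\le p^{j-k}$ on $|T|\le p^j$ for $j<k$.

The $P_k$ therefore converge to an entire equation with constant term $1$. It is unique, because an entire unit does not depend on $T$. These equations glue as $W'$ varies, and give $P_Z$. Since $P_Z$ has no zero with $|T|<1$, its coefficients satisfy $|c_k|\le1$. Finally, $w\in\cW^0$ lies outside the image of $Z$ exactly when all the $c_k$ vanish on $\UU^{d_0}\times\{w\}$, which is a Zariski closed condition.
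\end{proof}

\subsection{Density of Potentially Crystalline Points}

We will use the following standard criterion. An extension of a de Rham module $D''$ by a de Rham submodule $D'$ is de Rham if, for each $\eta$, all $\eta$-weights of $D'$ exceed all those of $D''$. Indeed, a de Rham $\BdR^+$-representation with positive weights has vanishing $H^1$.

\begin{Def}
A point $(r,\delta)\in\Vpar(\bar r)$ is \textit{very classical} if $r$ is potentially crystalline with generic Weil--Deligne representation and, for all $\eta$ and $i$, the $\eta$-weights of $D_i/D_{i-1}$ exceed those of $D_{i+1}/D_i$.
\end{Def}

\begin{Theo}\label{Thm:Density}
Very classical points are Zariski dense in $\Ypar(\bar r)$. Crystalline very classical points are Zariski dense in $\Xtri(\bar r)$.
\end{Theo}

\begin{proof}
We follow the usual argument for eigenvarieties. Let $Z$ be an irreducible component, and let $Z_0\subsetneq Z$ be a closed analytic subset containing $Z\setminus\Vpar(\bar r)$. We find a very classical point in $Z\setminus Z_0$.

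Algebraic characters are Zariski dense in $\cW$. So there is a point $(y_0,w_0)$, with $w_0$ algebraic, such that $P_Z(y_0,w_0,T)\ne1$. By Weierstrass preparation, there are a closed polydisc $W'$ around $(y_0,w_0)$ and $h\in\Q$ such that
$$Z'=Z\cap\Psi^{-1}\big(W'\times\{|T|\le p^h\}\big)$$
is finite and surjective over $W'$. The image of $Z_0\cap Z'$ is a closed subset of $W'$ of smaller dimension.

For any $b_0$, consider the points $(y,w)\in W'$ with $w=(z^{b_1},\dots,z^{b_l})$ and $b_{i,\eta}-b_{i+1,\eta}>b_0$ for all $i$ and $\eta$. They are Zariski dense in $W'$. So there is a point $(r,\delta)\in Z'\setminus Z_0$ with such a weight. If $b_0$ is large, the weights of the graded pieces are ordered as required, and $r$ is de Rham by the criterion above.

Write $\tilde\delta_i=z^{b_i}\psi_i$ with $\psi_i$ unramified. The Weil--Deligne representation of $r$ is a successive extension of the $\varrho_i\otimes\psi_i$. The valuations of the $\tilde\delta_i(\varpi_K)$ are bounded on $Z'$. So the valuations of the $\psi_i(\varpi_K)$ are as far apart as we wish when $b_0$ is large. The Weil--Deligne representation is then $\bigoplus\varrho_i\otimes\psi_i$, with $N=0$, and it is generic. If the $\varrho_i$ are trivial, it is unramified and $r$ is crystalline.
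\end{proof}

\subsection{Semistable Points}

Fix regular weights, and let $R^{\mathrm{st}}_{\bar r}$ be Kisin's semistable deformation ring with these weights. Its generic fiber is equidimensional of dimension $d_0$ (\cite[Thm.~3.3.4]{Kis08}). Let $q=p^f$ be the order of the residue field of $K$.

If $r$ is semistable, a full $(\varphi,N)$-stable flag of $D_{\mathrm{st}}(r)$ orders the eigenvalues $\alpha_1,\dots,\alpha_n$ of $\varphi^f$. It also defines a triangulation of $\Drig(r)$, with parameter $\delta$, say. We call the flag \textit{good} if:
\begin{enumerate}
\item[(a)] it is in general position with respect to the Hodge filtration, that is, $\wt_\eta\delta_1>\dots>\wt_\eta\delta_n$ for all $\eta$;
\item[(b)] the $\alpha_i$ are distinct, and $\alpha_1\cdots\alpha_i$ is a simple eigenvalue of $\varphi^f$ on $\bigwedge^iD_{\mathrm{st}}(r)$ for every $i$.
\end{enumerate}

\begin{Prop}\label{Prop:Semistable}
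\begin{enumerate}
\item The points admitting a good flag are Zariski dense in $\Spec R_{\bar r}^{\mathrm{st}}[1/p]$.
\item If $r$ has a good flag with parameter $\delta$, then $(r,\delta)\in\Xtri(\bar r)$.
\item In that case, let $\delta'$ be obtained from $\delta$ by replacing $(\delta_i,\delta_{i+1})$ with $(\delta_i\eta^{-k},\delta_{i+1}\eta^k)$, for some $i$, $\eta$ and $k>0$. Then $(r,\delta')\notin\Xtri(\bar r)$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) The generic fiber is formally smooth over the stack of filtered $(\varphi,N)$-modules (\cite[Prop.~3.3.1]{Kis08}). So it suffices to see that good flags exist on a dense open subset of that stack.

The pairs $(\Phi,N)$ with $N\Phi=q\Phi N$ and $N$ of a given Jordan type $(t_j)_j$ form an irreducible variety. At its generic point, $\Phi$ has eigenvalues $\beta_jq^k$ for $0\le k<t_j$, with the $\beta_j$ algebraically independent. Order these lexicographically in $(j,k)$. The resulting flag is stable under $N$ and satisfies (b). It satisfies (a) for a general Hodge filtration.

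(2) As the $\alpha_i$ are distinct, $\Hom(\cR(\delta_i),\cR(\delta_j))=0$ for $i\ne j$. Hence the framed deformations of $r$ to which the triangulation lifts are represented by a quotient $R'$ of $\widehat{\cO}_{\fX_{\bar r},r}$ (\cite[\S2.3]{BCh}, \cite[\S2]{Nak}). Let $\mathfrak{b}$ be the $(\varphi,\Gamma_K)$-module of endomorphisms of $\Drig(r)$ that preserve the triangulation. The tangent space of $R'$ has dimension $n^2-h^0(\mathfrak{b})+h^1(\mathfrak{b})$, and the obstructions lie in $H^2(\mathfrak{b})$. The Euler characteristic formula gives
$$\dim R'\ge n^2+d\,\frac{n(n+1)}{2}=d_0+nd.$$

Let $w_{i,\eta}\in R'$ be the $\eta$-weight of the $i$-th universal character, minus $\wt_\eta\delta_i$. Over an artinian quotient of $R'/(w_{i,\eta})$ the characters are locally algebraic. By (a), the deformation is then de Rham, and so it is semistable. Hence $\dim R'/(w_{i,\eta})\le d_0$. It follows that the $nd$ elements $w_{i,\eta}$ are algebraically independent modulo some minimal prime of $R'$. In particular, for a fixed $\eta$, the element $\phi=\prod_{i<j}(w_{i,\eta}-w_{j,\eta})$ is not nilpotent.

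Regard $\phi$ as a function on $\cT_K^n$. Choose an affinoid neighborhood $\Omega$ of $\delta$ so small that $\phi$ vanishes at all its nonregular points. Let $B$ be given by Lemma \ref{Lem:Family} with $L=K$. Let $I\subset B$ be the $\phi$-power torsion, and choose $k$ with $\phi^kI=0$. There is an artinian quotient $A$ of $R'$ in which $\phi^k\ne0$. The lemma gives a map $B\to A$, centered at a point $x$ where $D_B$ has fiber $\Drig(r)$ and parameter $\delta$. Since $\phi^k\ne0$ in $B_x$, the point $x$ lies in $\Sp B/I$.

By \cite[Thm.~0.2]{KL10}, the family $D_B$ comes from a Galois representation on some affinoid neighborhood $X$ of $x$ in $\Sp B/I$. After extending scalars, choosing a basis and shrinking $X$, we obtain a map $X\to\fX_{\bar r}\times\cT_K^n$ which sends $x$ to $(r,\delta)$. The subset $\{\phi\ne0\}$ is Zariski dense in $X$ and maps to $\Xtri(\bar r)$. Hence so does $x$.

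(3) The condition $\Hom(\cR(\delta'_1\cdots\delta'_i),\bigwedge^i\Drig(r))\ne0$ on a pair $(r,\delta')$ is Zariski closed by \cite{KPX}, so it holds on all of $\Xtri(\bar r)$. In our case the source is crystalline with Frobenius eigenvalue $\alpha_1\cdots\alpha_i$. By (b), the image of such a map lies in the saturated submodule $\cR(\delta_1\cdots\delta_i)$ of $\bigwedge^i\Drig(r)$. But $H^0(\cR(\eta^k))=0$ for $k>0$ (\cite[Prop.~6.2.8]{KPX}), so the map is zero.
\end{proof}

\section{Applications to Eigenvarieties}

\subsection{Notations and Settings}\label{SS:Settings}

Let $F$ be an imaginary CM field with totally real subfield $F^+$. We suppose that the places of $F^+$ above $p$ split in $F$, and denote their set by $S_p$. Let $\mathcal{G}$ be a unitary group in $n$ variables for $F/F^+$, compact at infinity. Let $U^p=\prod U_v$ be a sufficiently small tame level. Let $S\supset S_p$ be a finite set of split places such that $U_v$ is hyperspecial for $v\notin S$. For $v\in S$ fix a place $\tilde v$ of $F$ above $v$, and put $K_p=\prod_{v\in S_p}\GL_n(\cO_{F_{\tilde v}})$.

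Let $\hat S$ be the space of continuous $C$-valued functions on $\mathcal{G}(F^+)\backslash\mathcal{G}(\mathbb{A}_{F^+}^\infty)/U^p$, localized at the maximal ideal of the Hecke algebra attached to $\bar\rho:G_F\to\GL_n(k_C)$. We assume that $\hat S\ne0$. The \textit{Taylor--Wiles hypotheses} are the following (\cite[Hyp.~1.1]{BD}):
\begin{enumerate}
\item $p>2$ and $\zeta_p\notin F$;
\item $F/F^+$ is unramified, and $\mathcal{G}$ is quasi-split, at all finite places;
\item $\bar\rho$ is absolutely irreducible and $\bar\rho(G_{F(\zeta_p)})$ is adequate.
\end{enumerate}
We assume them from now on. The conjugate self-dual deformation ring $R_{\bar\rho,S}$ acts on $\hat S$, and $\fX_{\bar\rho,S}$ is its generic fiber. We write $\rho_v=\rho|_{G_{F_{\tilde v}}}$.

For $v\in S\setminus S_p$, only finitely many inertial types occur on $\fX_{\bar\rho_v}$. We say that $U^p$ is \textit{deep enough} if, for each such $v$, every irreducible smooth representation of $\GL_n(F_{\tilde v})$ with one of these types has a nonzero $U_v$-fixed vector. This holds once the $U_v$ are small, and we assume it.

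Fix a shape at each $v\in S_p$, with parameter space $\cT_v$, and put $\cT_p=\prod_v\cT_v$. The partitions define a parabolic subgroup $P$ of $\prod_{v\in S_p}\GL_n(F_{\tilde v})$. To $\delta\in\cT_p$ one attaches a representation $\pi(\delta)$ of its Levi quotient. It is the tensor product of the supercuspidal representation given by the $\varrho_i$, the algebraic representation given by the $\underline{k}_i$, and the character $\delta$. We include in $\pi(\delta)$ the fixed twist that is called $\jmath$ in \cite{BD} and $j'$ in \cite{Hua}. With this normalization, if the $(r_v,\delta_v)$ are very classical, then $\pi(\delta)$ embeds in the Jacquet module of the locally algebraic representation attached to $(r_v)_v$.

The eigenvariety $\cE(U^p)\subset\fX_{\bar\rho,S}\times\cT_p$ has as points the $(\rho,\delta)$ such that $\pi(\delta)$ embeds in Emerton's Jacquet module $J_P(\hat S^{\mathrm{an}}[\fm_\rho])$ (\cite[Thm.~1.4]{BD}). It is identified in \cite[\S4]{Hua} with the variety $D(V)$ constructed there. For the trianguline shape it is the usual eigenvariety of finite slope forms.

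We use four known results.

\smallskip
(P1) \textit{Patching} (\cite[\S2]{CEGGPS}, \cite[Th.~3.5]{BHS1}). There is a ring $R_\infty$ with generic fiber
$$\fX_\infty=\fX^p\times\prod_{v\in S_p}\fX_{\bar\rho_v},\qquad
\fX^p=\UU^g\times\prod_{v\in S\setminus S_p}\fX_{\bar\rho_v},$$
acting on a unitary Banach representation $\Pi_\infty$ of $\prod_{v\in S_p}\GL_n(F_{\tilde v})$. It is an algebra over a power series ring $S_\infty$ with augmentation ideal $\mathfrak{a}$. There are a surjection $R_\infty/\mathfrak{a}\to R_{\bar\rho,S}$ and a compatible isomorphism $\Pi_\infty[\mathfrak{a}]\cong\hat S$. The dual $M_\infty$ of the unit ball of $\Pi_\infty$ is finite projective over $S_\infty[\![K_p]\!]$. It gives an exact functor $\sigma^\circ\mapsto M_\infty(\sigma^\circ)$ from $\cO_C$-finite representations of $K_p$ to $R_\infty$-modules that are finite over $S_\infty$. The fiber of $M_\infty(\sigma^\circ)$ at $y\in\fX_\infty$ is dual to $\Hom_{K_p}(\sigma^\circ,\Pi_\infty[\fm_y])$.

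\smallskip
(P2) \textit{Locally algebraic vectors} (\cite[Lems.~4.17, 4.18, Thm.~4.35]{CEGGPS}; see \cite{Pyv} for the semistable case). At each $v\in S_p$ fix regular weights, an inertial type, and one of the conditions ``potentially crystalline'' or ``potentially semistable''. Let $R_\infty(\sigma)$ be the corresponding quotient of $R_\infty$. Let $\sigma$ be the corresponding locally algebraic representation of $K_p$ (\cite[\S8.2]{EG23}), with a lattice $\sigma^\circ$. Then $M_\infty(\sigma^\circ)$ is zero or maximal Cohen--Macaulay over $R_\infty(\sigma)$, so its support is a union of irreducible components. Suppose that $y$ lies in this support and that its components $r_v$ above $p$ are potentially crystalline and generic. Then $\Pi_\infty[\fm_y]$ contains the locally algebraic representation attached to $(r_v)_v$.

\smallskip
(P3) \textit{The patched eigenvariety} (\cite[Th.~3.21]{BHS1}, \cite[Thm.~1.7 and \S\S3--4]{BD}). Define $\cE_\infty\subset\fX_\infty\times\cT_p$ in the same way as $\cE(U^p)$, with $\Pi_\infty$ in place of $\hat S$. Then $\cE_\infty$ is a union of irreducible components of $\fX^p\times\prod_v\Ypar(\bar\rho_v)$. Its points over $\fX_{\bar\rho,S}$ are those of $\cE(U^p)$.

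\smallskip
(P4) \textit{Automorphic lifts} (\cite[Thm.~A.4.1]{BLGG}, \cite[Thm.~4.4.1]{BLGGT}). Suppose that $\bar\rho$ has an automorphic lift which is potentially diagonalizable above $p$. For $v\in S$ let $r_v$ be a lift of $\bar\rho_v$, potentially diagonalizable with regular weights if $v\in S_p$. Then $\bar\rho$ has an automorphic lift $\rho'$, unramified outside $S$, such that $\rho'_v$ and $r_v$ lie on a common irreducible component of the local lifting ring for each $v\in S$. For $v\in S_p$ this means the potentially crystalline lifting ring.

\smallskip
Since $\hat S\neq0$, the representation $\bar\rho$ has a Serre weight, and hence an automorphic lift of level prime to $p$. By Theorem \ref{Thm:PD}, (P4) therefore applies to all potentially crystalline lifts $r_v$ with regular weights.

We also recall two facts about an automorphic lift $\rho'$ of $\bar\rho$ unramified outside $S$. It descends to $\mathcal{G}$ by \cite{Lab}, and it occurs in $\hat S$ because $U^p$ is deep enough. Its local components are generic, so it defines a smooth point of $\Spec R_\infty(\sigma)[1/p]$ for the relevant $\sigma$ (\cite[Lem.~1.3.2]{BLGGT}, \cite[Thm.~D]{All}).

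\subsection{The Comparison Theorem}

\begin{Theo}\label{Thm:Main}
We have
$$\cE_\infty=\fX^p\times\prod_{v\in S_p}\Ypar(\bar\rho_v).$$
Consequently, a point $(\rho,\delta)\in\fX_{\bar\rho,S}\times\cT_p$ lies on $\cE(U^p)$ if and only if $(\rho_v,\delta_v)\in\Ypar(\bar\rho_v)$ for all $v\in S_p$.
\end{Theo}

\begin{proof}
After enlarging $C$, a given irreducible component of the right hand side has the form
$$\mathcal{Z}=\UU^g\times\prod_{v\in S}Z_v.$$
Here $Z_v$ is a geometrically irreducible component of $\fX_{\bar\rho_v}$ for $v\notin S_p$, and of $\Ypar(\bar\rho_v)$ for $v\in S_p$.

For $v\notin S_p$, choose $r_v\in Z_v$ lying on no other component. For $v\in S_p$, Theorem \ref{Thm:Density} provides a very classical point $(r_v,\delta_v)\in Z_v$. It is smooth, so it also lies on no other component. Let $y\in\fX_\infty$ be a point with components $(r_v)_{v\in S}$. Let $\sigma$ be the potentially crystalline type given by the weights and inertial types of the $r_v$ for $v\in S_p$.

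By (P4), there is an automorphic lift $\rho'$ lying on an irreducible component of $\Spec R_\infty(\sigma)[1/p]$ through $y$. The point $\rho'$ is smooth and lies in the support of $M_\infty(\sigma^\circ)$. By (P2), this support contains the whole component, and hence $y$. By (P2) again, $\Pi_\infty[\fm_y]$ contains the locally algebraic representation attached to $(r_v)_{v\in S_p}$. Therefore $(y,\delta)\in\cE_\infty$.

The only component through $(y,\delta)$ is $\mathcal{Z}$, so (P3) gives $\mathcal{Z}\subset\cE_\infty$. The last assertion also follows from (P3).
\end{proof}

This proves Theorem \ref{IntroMain}. Corollary \ref{IntroTri} is the case of the trianguline shape.

\subsection{De Rham Points}

Fix regular weights at each $v\in S_p$, and let $V_\lambda$ be the corresponding algebraic representation of $\prod_v\GL_n(F_{\tilde v})$. Let $R_\infty^{\mathrm{st}}$ and $R^{\mathrm{st}}_{\bar\rho,S}$ be the quotients of $R_\infty$ and $R_{\bar\rho,S}$ on which the representations at $S_p$ are semistable with these weights. Let $\mathrm{Iw}\subset K_p$ be the Iwahori subgroup.

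\begin{Prop}\label{Prop:Support}
Let $\sigma=V_\lambda\otimes\mathrm{Ind}_{\mathrm{Iw}}^{K_p}1$. Then the support of $M_\infty(\sigma^\circ)$ contains $\Spec R_\infty^{\mathrm{st}}$. Hence $R_{\bar\rho,S}^{\mathrm{st}}$ is finite over $\cO_C$, and all its $\overline{\Q}_p$-points are automorphic.
\end{Prop}

\begin{proof}
The support is closed and $R_\infty^{\mathrm{st}}$ is $\cO_C$-flat. By Proposition \ref{Prop:Semistable}(1), it suffices to treat a point $y$ of characteristic zero at which each $r_v$, for $v\in S_p$, has a good flag. Let $\delta_v$ be the parameter of this flag.

We use the trianguline shape, so that $P$ is the Borel subgroup. By Proposition \ref{Prop:Semistable}(2) and Theorem \ref{Thm:Main}, we have $(y,\delta)\in\cE_\infty$. So $J_P(\Pi_\infty[\fm_y]^{\mathrm{an}})$ contains an eigenvector $w$ with character $\pi(\delta)$. This character is the product of the dominant weight $\lambda$ and an unramified character. We view $w$ as a vector of $\Pi_\infty[\fm_y]$ that is fixed by a compact open subgroup of the unipotent radical of $P$.

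Let $\alpha$ be the simple root indexed by $(v,\eta,i)$, and put $k=\langle\lambda,\alpha^\vee\rangle+1$. Suppose that $X_{-\alpha}^kw\ne0$. By \cite[Prop.~4.4.4]{Em06}, this vector is an eigenvector in the Jacquet module with character $\pi(\delta)\alpha^{-k}$. By (P3) it gives a point $(r_v,\delta'_v)\in\Xtri(\bar\rho_v)$ of the kind excluded by Proposition \ref{Prop:Semistable}(3).

Hence $X_{-\alpha}^kw=0$ for every simple root $\alpha$, and $w$ is locally algebraic. The locally $V_\lambda$-algebraic vectors of $\Pi_\infty[\fm_y]$ form a representation $V_\lambda\otimes\pi$ with $\pi$ smooth admissible. We have shown that the Jacquet module of $\pi$ contains an unramified character. Thus $\pi^{\mathrm{Iw}}\ne0$, and $y$ lies in the support.

The module $M_\infty(\sigma^\circ)/(\mathfrak{a},\varpi)$ has finite length. So $R_\infty^{\mathrm{st}}/(\mathfrak{a},\varpi)$ is artinian, and $R^{\mathrm{st}}_{\bar\rho,S}$ is finite over $\cO_C$. At a $\overline{\Q}_p$-point $\rho$ of this ring, $\hat S[\fm_\rho]$ has nonzero locally algebraic vectors. Hence $\rho$ is automorphic for $\mathcal{G}$, and for $\GL_n$ by \cite{Lab}.
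\end{proof}

\begin{Theo}\label{Thm:deRham}
Let $F$ and $\rho$ be as in Theorem \ref{IntrodR}. Then $\rho$ is automorphic.
\end{Theo}

\begin{proof}
Let $\pi$ be an automorphic representation giving rise to $\bar\rho$. By \cite{Ber02}, $\rho$ is potentially semistable above $p$. As in the proof of \cite[Thm.~7.1]{Tho}, choose a solvable CM extension $F'/F$, linearly disjoint from $\overline{F}^{\ker\bar\rho}(\zeta_p)$, such that:
\begin{itemize}
\item $F'/F'^+$ is unramified at all finite places, and $4$ divides $[F'^+:\Q]$;
\item the places above $p$, and those where $\rho$ or $\pi$ ramifies, split in $F'/F'^+$;
\item $\rho|_{G_{F'}}$ is semistable above $p$.
\end{itemize}
There is then a definite unitary group over $F'^+$ which is quasi-split at all finite places, and the base change of $\pi$ descends to it. For a deep enough tame level we are in the setting of \S\ref{SS:Settings}. By Proposition \ref{Prop:Support}, $\rho|_{G_{F'}}$ is automorphic. It is irreducible, so $\rho$ is automorphic by solvable descent (\cite[Lem.~2.2.2]{BLGGT}).
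\end{proof}

\subsection{The Breuil--M\'ezard Conjecture}

Let $\bar r:G_K\to\GL_n(k_C)$. Choose regular weights, an inertial type, and one of the conditions ``potentially crystalline'' or ``potentially semistable''. Let $\sigma$ be the corresponding representation of $\GL_n(\cO_K)$, and $R_{\bar r}(\sigma)$ the corresponding lifting ring. For a Serre weight $W$, let $n_W(\sigma)$ be its multiplicity in the reduction of $\sigma$. We write $Z(-)$ for the $d_0$-dimensional cycle on $\Spec R^\Box_{\bar r}/\varpi$ defined by a quotient ring.

\begin{Cor}\label{Cor:BM}
Suppose that $p\nmid2n$. There are effective cycles $Z_W$ such that, for every $\sigma$ as above,
$$Z(R_{\bar r}(\sigma)/\varpi)=\sum_Wn_W(\sigma)\,Z_W.$$
\end{Cor}

\begin{proof}
We follow the method of \cite{Kis09} and \cite[\S5]{EG14}. By \cite[Cor.~A.7]{EG14} and \cite[Thm.~6.4.4]{EG23}, there is a global setting as in \S\ref{SS:Settings} with $F_{\tilde v}\cong K$ and $\bar\rho_v\cong\bar r$ for all $v\in S_p$, and with $S=S_p\cup\{v_1\}$. At the auxiliary place $v_1$ all lifts are unramified, and $U_{v_1}$ is the pro-unipotent radical of an Iwahori subgroup.

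Let $\sigma_p$ be a type for $K_p$ as in (P2). An irreducible component of $\Spec R_\infty(\sigma_p)[1/p]$ is a choice of local components. The global deformation ring with these local conditions has dimension at least $1$ (\cite[Prop.~1.5.1]{BLGGT}). It is finite over the semistable deformation ring of $\bar\rho|_{G_{F'}}$, for $F'$ chosen as in the previous proof (\cite[Lem.~1.2.3]{BLGGT}). So it is finite over $\cO_C$ by Proposition \ref{Prop:Support}, and it has a $\overline{\Q}_p$-point.

This point is automorphic by Theorem \ref{Thm:deRham}. It is therefore smooth, and $M_\infty(\sigma_p^\circ)$ is locally free there. By multiplicity one (\cite{Lab}, \cite[Thm.~8.2.1]{EG23}), its rank is the dimension of the $U_{v_1}$-invariants of a generic unramified representation, namely $n!$. Thus $M_\infty(\sigma_p^\circ)$ has generic rank $n!$ on every component of $R_\infty(\sigma_p)$.

Fix one place of $S_p$. At the others, fix a type $\sigma'$ whose lifting rings are nonzero. For a finite length representation $W$ of $\GL_n(\cO_K)$ over $k_C$, let $\mathcal{Z}(W)$ be the cycle of $M_\infty(W\otimes\sigma'^\circ)$ in dimension $\dim S_\infty-1$. It is additive in $W$. By the above and \cite[\S2.2]{EG14},
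$$\mathcal{Z}(\sigma^\circ/\varpi)=n!\;Z(R_{\bar r}(\sigma)/\varpi)\times Z',$$
where $Z'$ is a nonzero effective cycle independent of $\sigma$.

The reductions of algebraic representations generate the Grothendieck group. So for each Serre weight $W$ there is a unique cycle $Z_W$ with $\mathcal{Z}(W)=n!\,Z_W\times Z'$. It is effective because $\mathcal{Z}(W)$ is, and the formula follows by additivity.
\end{proof}

\appendix
\section{Families of Crystalline Representations}

Recall from \cite[\S1.4]{BLGGT} that $r$ is \textit{potentially diagonalizable} if, over some finite extension of $K$, it is crystalline and lies on the same geometric component of a crystalline lifting ring as a sum of characters. This does not depend on the lattice (\cite[Lem.~1.4.1]{BLGGT}). In order to apply (P4) we need the following statement. For earlier cases see \cite{BLGGT}, \cite{GK} and \cite{BLL}.

\begin{Theo}\label{Thm:PD}
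Every potentially crystalline representation $V$ of $G_K$ is potentially diagonalizable.
\end{Theo}

We may enlarge $K$ and $E$, and twist. So we assume that $V$ is crystalline, with weights $\mu_\eta=(\mu_{\eta,1}\ge\dots\ge\mu_{\eta,n})$ in $[0,h]$, and that it has a lattice with trivial reduction. We first join $V$ to a sum of characters through Breuil--Kisin modules. We then perturb this family to a crystalline one.

\subsection{Period Matrices}

Let $k$ be the residue field of $K$ and $\pi$ a uniformizer. Let $\xi\in W(k)[u]$ be the multiple of the minimal polynomial of $\pi$ with $\xi(0)=p$. Embed $W(k)[\![u]\!]$ in $\Ainf$ by $u\mapsto[\pi^\flat]$. For a reduced affinoid $E$-algebra $A$, put
$$\BB_A=\varprojlim_j(\BdR^+/t^j)\hot_{\Q_p}A,\qquad \BB'_A=(K\otimes_{\Q_p}A)[\![u-\pi]\!]\subset\BB_A.$$
For $x=t$ or $x=u-\pi$, let $x^\mu$ be the diagonal matrix whose $\eta$-component has entries $x^{\mu_{\eta,i}}$. Vectors are rows, and $\Lambda(Z)=\BB_A^nZ$ denotes the row lattice of a matrix $Z$. The lattice $\Lambda_\mu=\Lambda(t^\mu)=\Lambda((u-\pi)^\mu)$ is stable under $G_K$.

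Let $S$ be a complete local noetherian $\cO_E$-algebra with residue field $k_E$, and put $\fS_S=(W(k)\otimes S)[\![u]\!]$. A \textit{Kisin matrix} is a matrix $\Phi\in\Mat_n(\fS_S)$ such that $\xi^h\Phi^{-1}\in\Mat_n(\fS_S)$. Put $b=\Phi|_{u=0}$. The next lemma is a matrix form of constructions in \cite{Kis06} and \cite{Kis08}.

\begin{Lemma}\label{Lem:Period}
Given $\Phi$ and a map $\Sp A\to(\Spf S)^{\mathrm{rig}}$, there is $Z\in\Mat_n(\Bmax^+\hot A)$ with
$$\varphi(Z)=Zb,\qquad t^hZ^{-1}\in\Mat_n(\Bmax^+\hot A),\qquad Z\in\GL_n(\BB_A)\,\Phi\,\GL_n(\BB'_A).$$
Its construction commutes with base change, up to left multiplication by $\GL_n(A)$.
\end{Lemma}

\begin{proof}
The map $x\mapsto\varphi(x)-x\Phi$ on $(\cO_{\Cf}\otimes k_E)^n$ is surjective, and its kernel is spanned over $k_E$ by a basis of $(\Cf\otimes k_E)^n$. By d\'evissage, the solutions of $\varphi(x)=x\Phi$ in $(\Ainf\hot S)^n$ form a free $S$-module of rank $n$. Let $U$ be a matrix whose rows are a basis.

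Next, there is a unique $Y\equiv1\bmod u$ with $Y=\Phi\varphi(Y)b^{-1}$. It is obtained by iteration from $1$. The $j$-th correction lies in $p^{-h(j+1)}u^{p^j}\Mat_n(\fS_S)$, so $Y$ converges on the open unit disc. Put $Z=UY$. Then $\varphi(Z)=Zb$.

Choose $\mathfrak{t}\in\Ainf\setminus p\Ainf$ with $\varphi(\mathfrak{t})=\xi\mathfrak{t}$, and put $\mathfrak{l}=\prod_{j\ge0}\varphi^j(\xi/p)$. Then $\mathfrak{l}\mathfrak{t}\in\Q_p^\times t$, and $\mathfrak{t}$ and $\varphi(\mathfrak{l})$ are units in $\BdR^+$. Apply the same construction to $\xi^h\,{}^{\mathrm{t}}\Phi^{-1}$ to get $U^*$ and $Y^*$. The Frobenius equations give
$$U\,{}^{\mathrm{t}}U^*\in\mathfrak{t}^h\GL_n(S),\qquad Y\,{}^{\mathrm{t}}Y^*=\mathfrak{l}^h.$$
This proves the assertion on $Z^{-1}$. It also shows that $U\in\GL_n(\BB_A)$ and $\varphi(Y)\in\GL_n(\BB_A')$. As $Z=U\Phi\varphi(Y)b^{-1}$, the lemma follows.
\end{proof}

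We use the fundamental exact sequence of Banach spaces
\begin{equation}\label{eq:FES}
0\to\Q_p\to\mathcal{P}_j\to t^{-j}\BdR^+/\BdR^+\to0,\qquad\mathcal{P}_j=t^{-j}(\Bmax^+)^{\varphi=p^j}.
\end{equation}
It has the following consequence.

\begin{Lemma}\label{Lem:Rows}
Let $Z\in\GL_n(\Bmax\otimes E)$ satisfy $\varphi(Z)=Zb$ with $b\in\GL_n(W(k)\otimes E)$. Suppose that $\Lambda(Z)=\Lambda_\mu g$, where $g\in\GL_n(K'\otimes E)$ and $K'/K$ is finite. Then the $E$-span of the rows of $Z$ is a crystalline representation of $G_{K'}$ with weights $\mu$.
\end{Lemma}

\begin{proof}
For $\tau\in G_{K'}$, the matrix $\tau(Z)Z^{-1}$ is fixed by $\varphi$ and has entries in $\BdR^+\otimes E$. By \eqref{eq:FES} its entries lie in $E$. So the span is stable under $G_{K'}$. Its tensor product with $\Bmax$ is $(\Bmax\otimes E)^n$, and its tensor product with $\BdR^+$ is $\Lambda_\mu g$.
\end{proof}

Call a Kisin matrix $\Phi$ over $\cO_E$ \textit{crystalline} if its matrix $Z$ satisfies this hypothesis with $K'=K$, and write $V(\Phi)$ for the resulting representation. By \cite[\S1.2, Prop.~2.1.5]{Kis06}, the Frobenius matrix $\Phi_0$ of the contravariant Breuil--Kisin module of our lattice is crystalline, and $V(\Phi_0)\cong V$.

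\subsection{A Family of Kisin Matrices}

\begin{Prop}\label{Prop:Path}
After enlarging $K$ and $E$, there are a Kisin matrix $\Phi$ over some $S$, a connected reduced affinoid $\Sp A\subset(\Spf S)^{\mathrm{rig}}$, and distinct $E$-points $x_0,x_1$ of $\Sp A$, such that:
\begin{enumerate}
\item $\Phi\in\GL_n(\BB'_A)\,(u-\pi)^\mu\,\GL_n(\BB'_A)$;
\item $\Phi(x_0)$ and $\Phi(x_1)$ are crystalline, $V(\Phi(x_0))\cong V$, and $V(\Phi(x_1))$ is a sum of characters.
\end{enumerate}
\end{Prop}

\begin{proof}
\textit{Step 1: a diagonal reduction.} As the residual representation is trivial, we can choose the basis so that $\Phi_0$ is upper triangular modulo $\varpi_E$. Then so is $\xi^h\Phi_0^{-1}$. Enlarge $E$ so that it contains an element $z$ with $|\varpi_E|^{1/n}<|z|<1$, where $\varpi_E$ is the old uniformizer. Replace $\Phi_0$ by $\Delta^{-1}\Phi_0\Delta$, where $\Delta=\diag(z,z^2,\dots,z^n)$. This is again a crystalline Kisin matrix, with the same $V(\Phi_0)$, and its reduction is diagonal.

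For $\kappa:k\hookrightarrow k_E$, write the $\kappa$-component of this reduction as $\diag(\bar c_{\kappa,i}u^{\nu_{\kappa,i}})$ with units $\bar c_{\kappa,i}$. Each $j\times j$ minor of the $\kappa$-component of $\Phi_0$ is divisible by $\prod_{\eta\mid\kappa}(u-\eta(\pi))^{m_{\eta,j}}$, where $m_{\eta,j}$ is the sum of the $j$ smallest entries of $\mu_\eta$. For $j=n$ the quotient is a unit. Hence $\nu_\kappa$ is majorized by $\mu_\kappa=\sum_{\eta\mid\kappa}\mu_\eta$. By Rado's theorem,
$$\nu_\kappa=\sum_{w\in S_n}c_{\kappa,w}\,w\mu_\kappa,\qquad c_{\kappa,w}\in\Q_{\ge0},\quad\sum_wc_{\kappa,w}=1.$$

\textit{Step 2: a diagonal lift.} Let $e$ be a common denominator of the $c_{\kappa,w}$. Replace $\pi^\flat$ by an $e$-th root, $K$ by the corresponding extension $K(\pi^{1/e})$, and $\Phi_0(u)$ by $\Phi_0(u^e)$. This does not change $Z$, and it multiplies $\nu_\kappa$ by $e$.

Each old embedding above $\kappa$ has $e$ extensions $\eta$. Assign the permutation $w_\eta=w$ to $ec_{\kappa,w}$ of them. In the new notation, $\nu_\kappa=\sum_{\eta\mid\kappa}w_\eta\mu_\eta$. Lift the $\bar c_{\kappa,i}$ to units $c_{\kappa,i}$, and let $\Phi_1$ have $\kappa$-component
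$$\diag\Big(c_{\kappa,i}\prod_{\eta\mid\kappa}(u-\eta(\pi))^{(w_\eta\mu_\eta)_i}\Big)_{i}.$$
Then $\Phi_1\equiv\Phi_0\bmod\varpi_E$. The matrix $Z$ of $\Phi_1$ can be taken diagonal. So $\Phi_1$ is crystalline, and $V(\Phi_1)$ is a sum of characters.

\textit{Step 3: the local model.} Consider the projective $\cO_E$-scheme of $(W(k)\otimes R)[u]$-lattices lying between the standard lattice $\mathcal{L}$ and $\xi^h\mathcal{L}$. Let $\mathrm{Gr}_\mu$ be the Schubert cell of type $\mu$ in its generic fiber, and let $\mathcal{M}$ be the closure of $\mathrm{Gr}_\mu$. By \cite[Thm.~2.3.5]{Lev}, $\mathcal{M}$ is normal.

The column lattices of $\Phi_0$ and $\Phi_1$ are two $\cO_E$-points $y_0,y_1$ of $\mathcal{M}$ with the same reduction. The completed local ring $S_0$ of $\mathcal{M}$ at this reduction is a normal domain. Choose a basis of the universal lattice over $\fS_{S_0}$ lifting the columns of $\Phi_0\bmod\varpi_E$. It gives a Kisin matrix $\Phi'$ over $S_0$. For $j=0,1$ we have $\Phi_j=\Phi'(y_j)(1+\varpi_Eh_j)$ with $h_j\in\Mat_n(\fS_{\cO_E})$. Put
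$$S=S_0[\![z_0,z_1]\!],\qquad\Phi=\Phi'\cdot(1+z_0h_0+z_1h_1),$$
and let $x_0=(y_0,\varpi_E,0)$ and $x_1=(y_1,0,\varpi_E)$. Then $\Phi(x_j)=\Phi_j$.

The orbit map from the positive loop group onto $\mathrm{Gr}_\mu$ has a section over a dense open subset. A general translate of this subset contains $y_0$ and $y_1$. Choose $f\in S$ which vanishes on the preimage of the complement of this translate, but not at $x_0$ or $x_1$. Then (1) holds on every affinoid in $\{f\ne0\}$.

The space $(\Spf S)^{\mathrm{rig}}$ is normal and connected (\cite[Lem.~7.3.5]{dJ}), so $\{f\ne0\}$ is connected. It is an increasing union of affinoids. Hence $x_0$ and $x_1$ lie in the same connected component $\Sp A$ of one of them.
\end{proof}

\subsection{Approximation by Algebraic Lattices}

\begin{proof}[Proof of Theorem \ref{Thm:PD}]
Take $\Phi$, $A$, $x_0$, $x_1$ as in Proposition \ref{Prop:Path}, and $Z$ as in Lemma \ref{Lem:Period}. Then $\Lambda(Z)=\Lambda_\mu g$ with $g\in\GL_n(\BB'_A)$. Let $g_0\in\GL_n(K\otimes A)$ be the constant term of $g$.

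\textit{Step 1: we may assume that $g(x_j)=g_0(x_j)$ for $j=0,1$.} The matrices over $\BB'_A$ that preserve $\Lambda_\mu$ form an algebra, defined by divisibility conditions on the entries. It is closed under taking constant terms. Since $\Phi(x_j)$ is crystalline, $g(x_j)$ is the product of a unit of this algebra and a constant matrix. Hence $s_j=g(x_j)g_0(x_j)^{-1}$ preserves $\Lambda_\mu$, and $s_j\equiv1\bmod(u-\pi)$.

Choose $\epsilon_j\in A$ with value $1$ at $x_j$ and $0$ at the other point. Then $s=1+\sum_j\epsilon_j(s_j-1)$ is a unit of the same algebra. Replace $g$ by $s^{-1}g$.

\textit{Step 2: approximation of $g$.} Let $I\subset A$ be the ideal of $\{x_0,x_1\}$. Modulo $t^h$, the entries of $g-g_0$ lie in $(\BdR^+/t^h)\hot I$; we may assume $h\ge1$. By Colmez's theorem \cite{Col12}, $\overline{K}$ is dense in $\BdR^+/t^h$. So there are a finite extension $K'/K$ and a matrix $g'\in g_0+\Mat_n(K'\otimes I)$ as close to $g$ modulo $t^h$ as we wish. Then $g'$ is invertible over $\BB_A$, and $\theta=g'^{-1}g$ is close to $1$ modulo $t^h$.

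\textit{Step 3: correction of $Z$.} We have $t^h\BB_A^n\subset\Lambda(Z)\subset\BB_A^n$. Consider the Banach space
$$\mathcal{B}=\{x\in(\mathcal{P}_h\hot A)^n\ :\ xZ\in\BB_A^n\}.$$
The sequence \eqref{eq:FES} stays exact after $\hot A$. Hence the map $\beta:\mathcal{B}\to\BB_A^n/\Lambda(Z)$ given by $x\mapsto xZ$ is surjective. It kills the standard basis vectors.

The map $\beta':x\mapsto xZ\theta$ tends to $\beta$ in operator norm as $\theta\to1$. By the open mapping theorem, $\beta'$ is also surjective for $\theta$ close to $1$, with a uniform bound on preimages. So there is a matrix $X\in\Mat_n(\mathcal{P}_h\hot A)$, as close to $1$ as we wish, whose rows lie in $\ker\beta'$.

Put $Z'=XZ$. Then $\varphi(Z')=Z'b$, and the rows of $Z'$ lie in $\Lambda(Z)\theta^{-1}=\Lambda_\mu g'$. Write $Z'=Qt^\mu g'$ with $Q\in\Mat_n(\BB_A)$. Comparing determinants, $\det X$ is $\det Q$ times a unit of $\BB_A$. It also lies in $\mathcal{P}_{nh}\hot A$, so $\det X\in A$ by \eqref{eq:FES}. Being close to $1$, it is a unit. Hence $Q$ is invertible, and
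$$\Lambda(Z')=\Lambda_\mu g'.$$

\textit{Step 4: conclusion.} For $\tau\in G_{K'}$ we have $\tau(Z')=c(\tau)Z'$, where the matrix $c(\tau)=\tau(Q)\varepsilon(\tau)^\mu Q^{-1}$ depends continuously on $\tau$. By Lemma \ref{Lem:Rows}, the value of $c(\tau)$ at each point $x$ of $\Sp A$ has entries in the residue field of $x$. As $A$ is reduced, $c(\tau)\in\GL_n(A)$. So the $A$-span of the rows of $Z'$ is a continuous representation $V_A$ of $G_{K'}$, and its fibers are crystalline with weights $\mu$.

At $x_j$ we have $g'=g$, so that $\Lambda(Z')=\Lambda(Z)$. By \eqref{eq:FES}, $X(x_j)\in\GL_n(E)$. The fiber of $V_A$ at $x_0$ is therefore $V|_{G_{K'}}$, and the fiber at $x_1$ is a sum of characters.

Enlarge $K'$ so that $G_{K'}$ acts through $1+\varpi_E\Mat_n(A^\circ)$. Then $V_A$ defines a map from $\Spec A$ to the generic fiber of a crystalline lifting ring of the trivial representation. That generic fiber is regular (\cite[Thm.~3.3.8]{Kis08}). The scheme $\Spec A$ is connected and has an $E$-point, so it is geometrically connected. Hence the images of $x_0$ and $x_1$ lie on the same geometric irreducible component.
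\end{proof}

\end{document}
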